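\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\G{\mathcal{G}}
\def\L{\mathcal{L}}
\def\id{\mathrm{id}}
\def\Lip{\mathrm{Lip}}
\def\dist{\mathrm{dist}}

\title{Deterministic cubature of multi-dimensional $SDE$'s\\ at the Monte Carlo rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic construction of $N$ weighted piecewise linear paths which can replace the $d$-dimensional Brownian motion in an $SDE$ with a weak error $N^{-1/2+o(1)}$. The paths and their signed weights depend only on $d$ and $N$, and each of them is computed in time $N^{o(1)}$. The bound holds in every state dimension, without ellipticity or commutation, for a class of bounded smooth coefficients containing the analytic and Gevrey classes. On this class the exponent $\frac12$ is optimal. Functional quantization and iterated cubature formulas of fixed degree give only powers of $1/\log N$. The proof combines a quantization of the signature with rough path estimates and pseudorandom generators.
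\end{abstract}

\section{Introduction}

Functional quantization replaces a random path by a finite list of weighted deterministic paths. Applied to the Brownian motion driving an $SDE$, it turns the equation into finitely many $ODE$'s and expectations into finite sums. This was done for a class of diffusions including most scalar ones in~\cite{LP}, and used for option pricing in~\cite{PP}. Pag\`es and Sellami~\cite{PS} proved by rough path methods that the procedure converges for multi-dimensional equations. Its attraction is that one list, computed once, serves for every equation. Its weakness is speed. The quantization error of Brownian motion with $N$ paths is of order $(\log N)^{-1/2}$, and no deterministic quadrature does better on Lipschitz functionals of the whole path~\cite{CDMR}. For smooth functionals, a Romberg extrapolation, which introduces signed weights, was conjectured to give about $(\log N)^{-3/2}$ (see~\cite{PP,PS}).

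Cubature on Wiener space~\cite{KUS,LV} has the same form, but aims only at expectations $\E f(X_1)$. A formula of degree $m$ iterated over $n$ time steps has error $O(n^{-(m-1)/2})$ and exponentially many paths, so the rate is again a power of $1/\log N$. Polynomial cost is recovered in~\cite{LL,MRY} by reducing the support in the state space after each step, but the outcome then depends on the equation. An order $N^{-1}$ is reported in~\cite{SK} for a recombined formula, under a uniform H\"ormander condition and in dimension at most six. Formulas of high degree with very good numerical behaviour are computed in~\cite{KCF}, starting from orthogonal arrays. For randomized quasi-Monte Carlo methods, the order $N^{-1+\varepsilon}$ is known with constants which grow with the number of time steps~\cite{OPH}, and uniformly in this number when the diffusion matrix is constant~\cite{ODY}. To our knowledge, for general vector fields, no explicit list of paths chosen independently of the equation was known to converge at any positive power of $1/N$. Yet $N$ random paths achieve $N^{-1/2}$ on each given equation.

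Our aim is to close this gap. Consider the Stratonovich equation
\begin{equation}\label{SDE}
dX_t=V_0(X_t)\,dt+\sum_{i=1}^dV_i(X_t)\circ dW^i_t,\qquad X_0=x_0\in\R^D,\quad t\in[0,1],
\end{equation}
and let $\Phi_\omega(x_0)$ be the terminal value of the $ODE$ obtained when $(t,W_t)$ is replaced by a piecewise linear path $\omega$. We construct paths $\omega_i$ and weights $p_i$, depending only on $d$ and $N$, such that
\[
\Big|\E f(X_1)-\sum_{i=1}^Np_i\,f\big(\Phi_{\omega_i}(x_0)\big)\Big|\le N^{-\frac12+o(1)}
\]
whenever the derivatives of order $j$ of the $V_i$ and of $f$ are bounded by $e^{O(1+j^2)}$ (Theorem~\ref{Main}). A standard rank argument shows that no choice of paths and weights has a better exponent on this class. On the way we obtain an explicit equal-weight list which approximates the law of $X_1$ within $\exp(-\sqrt{\log N})$ in Wasserstein distance (Theorem~\ref{Equal}).

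The proof starts from the following observation. At accuracy $2^{-R^2}$, the flows that matter expand distances by at most $e^{CR}$, a fact close in spirit to the tail estimates of~\cite{CLL}. The equation therefore behaves like a machine with about $R$ bits of memory which reads the noise once. Such machines are the subject of space-bounded pseudorandomness~\cite{NIS,INW}. A direct use of this theory would cost too many bits, because the machine makes too many steps. We first reduce their number to $2^{o(R)}$ by quantizing the truncated signature of the noise on short blocks. The generator of~\cite{INW} then gives a formula of moderate accuracy with only $2^{o(R^2)}$ paths.

We then correct this formula by a Richardson (or parametrix) iteration. This way of reducing the error of a generator with signed weights comes from~\cite{AKM,CDRST,PV,HOZ}, following~\cite{BCG}; related expansions of semigroups appear in~\cite{AB}. The successive corrections are coupled by a form of Ta-Shma's walk~\cite{TS}, extended to operators in~\cite{JMRW}, which is what gives the exponent $\frac12$. We include proofs of the combinatorial lemmas in the form needed.

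The result is asymptotic. The term $o(1)$ decreases very slowly, and we do not propose the formula for numerical use as it stands. We do not know whether the same rate can be reached explicitly with positive weights; the analogous question for generators is discussed in~\cite{DEW}.

Section~2 collects background on flows and on pseudorandomness. The results are stated in Section~3. Section~4 is devoted to the equal-weight formula. Section~5 treats its correction and ends with the proofs of the theorems. The lower bound is proved in the Appendix.

\bigskip
\noindent{\sc Notations:} $\bullet$ $\|g\|_\infty$ is the supremum norm and $\|g\|_{C^j}=\max_{|\alpha|\le j}\|\partial^\alpha g\|_\infty$. For a family $V=(V_0,\dots,V_d)$ we take the maximum over its members. Distances between functions are uniform distances.

\noindent$\bullet$ For $B\ge1$, $\G_B$ is the set of smooth functions, or vector fields, on $\R^D$ such that
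\[
\|\partial^\alpha g\|_\infty\le e^{B(1+|\alpha|^2)}\qquad\mbox{for every multi-index }\alpha .
\]

\noindent$\bullet$ Vector fields act as first order differential operators. For a word $w=w_1\cdots w_j$ in $\{0,\dots,d\}$ we set $|w|=j$ and $V_w=V_{w_1}\cdots V_{w_j}$.

\noindent$\bullet$ $(P_t)$ is the semigroup of~(\ref{SDE}) and $\L=V_0+\frac12\sum_{i\ge1}V_i^2$ is its generator.

\section{Background and preliminary results}

\subsection{Cubature formulas}

A {\em path of duration $\tau$} is a continuous piecewise linear map $\omega:[0,\tau]\to\R^{d+1}$ with $\omega_0=0$ and $\omega^0_t=t$. Its length is the sum of the variations of its coordinates. For an interval $I\subset[0,\tau]$, $\Phi^U_{\omega,I}$ is the flow over $I$ of $dx=\sum_{i=0}^dU_i(x)\,d\omega^i$. We omit $I$ when $I=[0,\tau]$, and $U$ when $U=V$. If all the maps $\Phi^U_{\omega,I}$ are $M$-Lipschitz, the variation of constants formula gives
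\begin{equation}\label{pert}
\|\Phi^U_\omega-\Phi^{U'}_\omega\|_\infty\le M\,\mathrm{length}(\omega)\,\|U-U'\|_\infty .
\end{equation}

A {\em formula} is a finite formal sum $\mu=\sum_ip_i[\omega_i]$ with real weights. Its {\em size} is the number of terms, and $\|\mu\|=\sum_i|p_i|$. Formulas are multiplied by concatenating paths. The unit $1$ is the path of duration $0$. Both the size and $\|\cdot\|$ are submultiplicative. A formula acts on functions by
\[
\mu g=\sum_ip_i\;g\circ\Phi_{\omega_i},
\]
and then $(\mu\mu')g=\mu(\mu'g)$ and $\|\mu g\|_\infty\le\|\mu\|\,\|g\|_\infty$. We write $Q_t$ for the average of the $2^d$ straight paths with increment $(t,\sqrt t\,\varepsilon)$, $\varepsilon\in\{-1,1\}^d$.

\subsection{Signatures and flows}

The {\em signature} of $\omega$ on $I$ is the family of iterated integrals
\[
S^w_I=\int_{t_1<\dots<t_j,\ t_i\in I}d\omega^{w_1}_{t_1}\cdots d\omega^{w_j}_{t_j}.
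\]
By Chen's relation, the terms with $|w|\le m$ for a concatenation are determined by the same terms for its pieces. Set
\[
|\omega|_I^2=2\max_{0\le i,j\le d}|S_I^{ij}| .
\]
Since $2S^{ii}_I=(S^i_I)^2$, we have $|S^i_I|\le|\omega|_I$. Chen's relation then gives $|\omega|_{I\cup I'}\le|\omega|_I+|\omega|_{I'}$ for adjacent intervals.

\begin{Lemma}\label{Davie}
Let $U$ be a family of vector fields on $\R^n$. Assume that $|\omega|^2_I\le K|I|$ for every interval $I$.

\noindent$(a)$ If $\sigma:=\|U\|_{C^2}\sqrt{K|I|}\le1$, then $\|\Phi^U_{\omega,I}-\id\|_\infty\le C\big(\|U\|_{C^2}|\omega|_I+\sigma^3\big)$ with $C=C(d,n)$.

\noindent$(b)$ If $\|U\|_{C^3}\le M$, there are $c,C>0$ depending on $d,n,M$ such that $K|I|\le c$ implies
\[
\|\Phi^U_{\omega,I}-\id\|_{C^1}\le C\big(|\omega|_I+(K|I|)^{3/2}\big).
\]
\end{Lemma}

\begin{proof}
The homogeneous $\frac52$-variation on $I$ of the step-two lift of $\omega$ is at most $C\sqrt{K|I|}$. Davie's estimate (\cite{DAV}, or \cite[Corollary~10.15]{FV} with $p=\frac52$, $\gamma=3$) therefore reads
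\[
\Big\|\Phi^U_{\omega,I}-\id-\sum_{1\le|w|\le2}S^w_I\,U_w\id\Big\|_\infty\le C\sigma^3 .
\]
This gives $(a)$. For $(b)$, apply $(a)$ to the fields $(x,v)\mapsto(U_i(x),\chi(v)DU_i(x)v)$, where $\chi$ is a cutoff equal to $1$ on $\{|v|\le2\}$. If $c$ is small, a solution starting with $|v|=1$ stays in this set during $I$, so its second component is the derivative of the flow applied to $v$.
\end{proof}

\subsection{Small-bias sets and generators}

Let $n\ge1$, $\lambda\in(0,1)$ and $t=\lceil\log_2(n/\lambda)\rceil$. Following~\cite{AGHP}, let $\mathcal B(n,\lambda)$ be the list of the vectors $(\mathrm{Tr}(x^iy))_{0\le i<n}\in\F_2^n$, indexed by $(x,y)\in\F_{2^t}^2$. It has $4^t\le(2n/\lambda)^2$ entries. If $\beta$ is a uniform entry and $\xi\ne0$, then $\E(-1)^{\xi\cdot\beta}$ is the probability that $\sum_i\xi_ix^i=0$, so it lies in $[0,\lambda]$.

Let $\mathcal H$ be a Hilbert space. On $L^2(\F_2^n;\mathcal H)$ let $H\varphi(v)=\E\,\varphi(v+\beta)$, and let $J$ be the projection onto constant functions. Expanding in characters gives
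\begin{equation}\label{mix}
\|H-J\|\le\lambda .
\end{equation}

A {\em program} of width $\nu$ reads letters $y_1,y_2,\dots\in\F_2^b$ in order. It has at most $\nu$ states and a given initial state. The $i$-th letter moves the state by a map depending on $i$ and $y_i$. The output is a function of the final state, of modulus at most $1$. The generator of~\cite{INW} is defined by $r_0=b$, $\Gamma_0(y)=y$ and
\[
\Gamma_{j+1}(y,\beta)=\big(\Gamma_j(y),\Gamma_j(y+\beta)\big),\qquad y\in\F_2^{r_j},\quad\beta\in\mathcal B(r_j,\lambda).
\]
Thus $\Gamma_j$ maps $r_j$ bits to $2^j$ letters, and $r_{j+1}\le r_j+2\log_2(2r_j/\lambda)$.

\begin{Lemma}\label{INWlem}
For a program of width $\nu$ reading at most $2^j$ letters, the mean outputs under independent uniform letters and under $\Gamma_j(y)$, with $y$ uniform, differ by at most $2^j\nu^{3/2}\lambda$.
\end{Lemma}

\begin{proof}
Represent maps of the state set by matrices with one entry $1$ in each row. They have norm $1$ on $\ell^\infty$ and at most $\sqrt\nu$ on $\ell^2$. Let $\epsilon_i$ be the largest error, in operator norm on $\ell^\infty$, in the mean transition matrix of $2^i$ consecutive steps fed with $\Gamma_i$. If $T(y)$ and $T'(y)$ are the transition matrices of two such windows, then by~(\ref{mix}) the matrix $\E\,T(y)T'(y+\beta)-\E T\,\E T'$ has norm at most $\nu\lambda$ on $\ell^2$, hence at most $\nu^{3/2}\lambda$ on $\ell^\infty$. So $\epsilon_0=0$ and $\epsilon_{i+1}\le2\epsilon_i+\nu^{3/2}\lambda$.
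\end{proof}

The next lemma is a simple case of the wide replacement walk of~\cite{TS,JMRW}. Let $v_1$ be uniform in $(\F_2^r)^s$ and let $v_{i+1}=v_i+\beta_i$, where the $\beta_i$ are independent uniform entries of $\mathcal B(rs,\lambda)$. Let $y_i\in\F_2^r$ be the coordinate of $v_i$ of index $i \bmod s$. We call $(y_1,\dots,y_k)$ the {\em $(r,s,\lambda)$-walk}.

\begin{Lemma}\label{Walk}
Let $F_1,\dots,F_k$ be functions on $\F_2^r$ whose values are operators on $\mathcal H$, and let $\bar F_i$ be their means. If $\|F_i(y)\|\le M$ and $\|\bar F_i\|\le M\lambda$ for all $i$ and $y$, then
\[
\big\|\E\,F_k(y_k)\cdots F_1(y_1)\big\|\le(2M)^k\lambda^{k(1-1/s)} .
\]
\end{Lemma}

\begin{proof}
Let $\mathsf F_i$ be the multiplication, on $L^2((\F_2^r)^s;\mathcal H)$, by $F_i$ evaluated at the coordinate $i\bmod s$. The expectation is $J\mathsf F_kH\mathsf F_{k-1}\cdots H\mathsf F_1J$. Write each $H$ as $J+(H-J)$. We get $2^{k-1}$ terms, each a product of factors
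\[
J\,\mathsf F_{i+\ell}\,(H-J)\cdots(H-J)\,\mathsf F_{i+1}\,J
\]
whose lengths $\ell$ add up to $k$. It suffices to bound each factor by $M^\ell\lambda^{\ell(1-1/s)}$. For $\ell=1$ this follows from the bound on $\bar F_i$. For $\ell>s$ it follows from~(\ref{mix}), since $\ell-1\ge\ell(1-1/s)$.

For $2\le\ell\le s$ the factor vanishes. Indeed, given the $\beta_i$, any $s$ consecutive $y_i$ are translates of distinct coordinates of $v_1$, so they are independent and uniform. When the differences $H-J$ are expanded, every term is therefore $\pm\bar F_{i+\ell}\cdots\bar F_{i+1}$, and the signs add up to $0$.
\end{proof}

\section{Cubature of $SDE$'s}

\subsection{Main results}

The dimension $d$ of the noise is fixed throughout.

\begin{Theorem}\label{Main}
There is a deterministic algorithm which, given $N$, produces paths $\omega_1,\dots,\omega_N$ of duration $1$ and rational weights $p_1,\dots,p_N$ of sum $1$ with the following properties.

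\smallskip
\noindent$(a)$ For all $D\ge1$ and $B\ge1$ there is $N_0=N_0(d,D,B)$ such that, for $N\ge N_0$,
\[
\Big|\E f(X_1)-\sum_{i=1}^Np_i\,f\big(\Phi_{\omega_i}(x_0)\big)\Big|\le N^{-\frac12+c_0(\log\log N)^{-1/11}}
\]
for all $x_0\in\R^D$, all $V_0,\dots,V_d\in\G_B$, and all smooth $f$ satisfying $|\partial^\alpha f(x)|\le e^{B(1+|\alpha|^2+|x-x_0|)}$ for every $\alpha$ and $x$. The constant $c_0$ is absolute.

\smallskip
\noindent$(b)$ We have $\sum_i|p_i|=N^{o(1)}$. Given $i$, the weight $p_i$ and the list of the linear pieces of $\omega_i$ are computed in time $\exp(O((\log N)^{2/3}))$. Their increments are given exactly, as signed square roots of rationals.
\end{Theorem}

\begin{Theorem}\label{Equal}
There is a deterministic algorithm which, given $N$, produces a list of at most $N$ paths of duration $1$, each in time $N^{o(1)}$, with the following property. For $N\ge N_0(d,D,B)$, all $x_0$ and all $V_0,\dots,V_d\in\G_B$, the empirical measure of the points $\Phi_{\omega_i}(x_0)$ is within $\exp(-\sqrt{\log N})$ of the law of $X_1$ in the $1$-Wasserstein distance.
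\end{Theorem}

\begin{Proposition}\label{Lower}
Let $D\ge2$, $B\ge1$ and $N\ge3$. For any $N$ paths of duration $1$ and any real weights there are $V_0,\dots,V_d,f\in\G_B$ for which the error in Theorem~\ref{Main}$(a)$, with $x_0=0$, is at least $N^{-1/2}\exp(-C(1+\log\log N)^4)$. The constant $C$ is absolute.
\end{Proposition}

\noindent{\bf Remarks.} $\bullet$ A function with $\|\partial^\alpha g\|_\infty\le M^{|\alpha|+1}(|\alpha|!)^\gamma$ belongs to $\G_B$ for some $B$. So the theorems cover all Gevrey classes, and in particular coefficients which are bounded and holomorphic in a strip.

\noindent$\bullet$ Time-dependent coefficients and averages $\int_0^1g(X_t)\,dt$, $g\in\G_B$, are treated by adding a coordinate to $X$. This does not change the paths or the weights. Other time horizons follow by scaling.

\subsection{Parameters and the periodic setting}\label{Param}

The construction depends on $d$ and on a large integer $k$. Set
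\[
s=\lfloor(\log_2k)^{1/11}\rfloor,\qquad m=s^{10},\qquad R=s^3k,\qquad L=s^6k,\qquad\Lambda=2^{sR},\qquad\eta=\Lambda^{-R}.
\]
Then $R^2=kL$, $\Lambda=2^{L/s^2}$ and $\eta=2^{-skL}$. The formula will have about $2^{2kL}$ paths and an error of about $2^{-kL}$. A loss $\Lambda^{Ck}=2^{CkL/s^2}$ is negligible on this scale. We use four time scales, all powers of $2$:
\[
\delta=4^{-L}\quad<\quad h=\Lambda^{-8}\quad<\quad\theta=2^{-\lceil20L/m\rceil}\quad<\quad u=2^{-\lceil\frac32\log_2L\rceil}.
\]
From now on $c,C>0$ depend only on $d,D,B$, and $k$ is large in terms of these. For instance $e^{CR}\le\Lambda^{1/4}$, $\Lambda^C\le2^L$ and $L^{3/4}\le R$.

Until Section~\ref{Proofs}, all functions and vector fields on $\R^D$ are $2\pi\rho$-periodic in each variable, where $\rho=sR$, and $V_0,\dots,V_d\in\G_B$. Let $E(\Theta)$ be the span of the functions $e^{i\xi\cdot x}$ with $\xi\in\rho^{-1}\Z^D$ and $|\xi|_\infty\le\Theta$. Its dimension is at most $(3\rho\Theta)^D$ for $\Theta\ge1$. Let $\Pi_\Theta$ be the Fourier projection onto it, and set $E_q=E(\Lambda^q)$. By Bernstein's inequality, every $g\in E(\Theta)$ satisfies
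\begin{equation}\label{Bern}
\|\partial^\alpha g\|_\infty\le\Theta^{|\alpha|}\|g\|_\infty,\qquad|g(z)|\le e^D\|g\|_\infty\ \mbox{ on }\ \Sigma_\Theta:=\{z\in\C^D:|\mathrm{Im}\,z|_\infty\le1/\Theta\}.
\end{equation}

\begin{Lemma}\label{Trunc}
Let $\Theta\ge\exp(L^{2/3})$. Then $\|g-\Pi_\Theta g\|_{C^4}\le\exp(-c\log^2\Theta)$ for every $g\in\G_B$. Moreover there are vector fields $\widetilde V^\Theta$ on $\C^D=\R^{2D}$, not necessarily periodic, with $\|\widetilde V^\Theta\|_{C^3}\le C$ and $\widetilde V^\Theta=\Pi_\Theta V$ on $\Sigma_\Theta$.
\end{Lemma}

\begin{proof}
For every $j$ we have $|\hat g(\xi)|\le e^{B(1+j^2)}|\xi|_\infty^{-j}$. Optimizing in $j$ gives $|\hat g(\xi)|\le C\exp(-c\log^2|\xi|_\infty)$ for $|\xi|_\infty\ge1$. Summation over $|\xi|_\infty>\Theta$ yields the first claim, the density $\rho^D\le L^D$ of the frequencies being absorbed.

In particular $\|\Pi_\Theta V\|_{C^4}\le C$. By~(\ref{Bern}), the derivatives of $\Pi_\Theta V$ of order at most $4$ are bounded by $C$ on $\Sigma_\Theta$. This set is closed and convex, so they form a Whitney jet of bounded norm. Whitney's extension operator has a norm independent of the closed set~\cite[Chapter~VI, Theorem~4]{STE}, which gives $\widetilde V^\Theta$.
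\end{proof}

\section{Quantization of the signature and an equal-weight formula}

\subsection{Good paths}

A {\em lattice path} is a concatenation of segments with increments $(\delta,\sqrt\delta\,\varepsilon)$, $\varepsilon\in\{-1,1\}^d$. Let $Z$ be the lattice path with independent uniform signs. A {\em dyadic interval} is an interval $[i2^{-j},(i+1)2^{-j}]$ with $2^{-j}\ge\delta$.

Consider the signature of $Z$ on a dyadic interval $I$. For $i\neq j$, both nonzero, $S^{ij}_I$ is a Rademacher sum conditionally on $Z^i$. Also $S^{ii}_I=\frac12(S^i_I)^2$, while $|S^{0j}_I|$ and $|S^{j0}_I|$ are at most $|I|$ times the oscillation of $Z^j$ on $I$. The Khintchine and Doob inequalities show that $|Z|_I^2$ has $L^p$-norm at most $C_d\,p\,|I|$ for all $p\ge2$. We may thus fix an integer $\kappa=\kappa(d)$ such that
\begin{equation}\label{subexp}
\E\exp\big(|Z|_I^2/(\kappa|I|)\big)\le2 .
\end{equation}

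\begin{Definition}
A lattice path $\omega$ of duration $\tau\le1$ is {\em regular} if
\begin{equation}\label{R1}
|\omega|_I^2\le4\kappa L|I|\qquad\mbox{for every dyadic }I\subset[0,\tau].
\end{equation}
It is {\em good} if moreover, summing over the dyadic intervals $I\subset[0,\tau]$ of length $u$,
\begin{equation}\label{R2}
\sum_I|\omega|_I^2\le\kappa(\tau+3Lu).
\end{equation}
\end{Definition}

\begin{Lemma}\label{Good}
$(a)$ The walk $Z$ of duration $\tau\le1$ is good with probability at least $1-2^{1-3L}$.

\noindent$(b)$ A regular path satisfies $|\omega|^2_I\le CL|I|$ for every interval $I$.

\noindent$(c)$ Let $\omega$ be good, of duration $\tau$, and let $U$ be vector fields on $\R^D$ or $\R^{2D}$ with $\|U\|_{C^3}\le C$. For every interval $I$, both $\|\Phi^U_{\omega,I}-\id\|_\infty$ and $\log\Lip(\Phi^U_{\omega,I})$ are at most
\[
C\big(1+\sqrt{L\tau}+L^{3/4}\tau\big).
\]
\end{Lemma}

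\begin{proof}
$(a)$ There are at most $2\cdot4^L$ dyadic intervals. By~(\ref{subexp}), condition~(\ref{R1}) fails with probability at most $4\cdot4^Le^{-4L}\le2^{-3L}$. By independence, (\ref{R2}) fails with probability at most $2^{\tau/u}e^{-\tau/u-3L}\le2^{-3L}$.

$(b)$ If $I$ lies inside one step, then $|\omega|^2_I\le|I|$. Any interval is the union of at most two such pieces and of at most two dyadic intervals of each length. Use subadditivity and sum a geometric series.

$(c)$ Cut $I$ at the multiples of $u$. Since $Lu\to0$, Lemma~\ref{Davie}$(b)$ applies to each piece, with $K=CL$. The two end pieces contribute at most $C$. By the Cauchy--Schwarz inequality and~(\ref{R2}), the other pieces contribute at most
\[
C\sqrt{\frac\tau u(\tau+3Lu)}+C\,\frac\tau u\,(Lu)^{3/2}\le C\big(\sqrt{L\tau}+L^{3/4}\tau\big).\qedhere
\]
\end{proof}

\subsection{Quantization of short blocks}

\begin{Lemma}\label{Block}
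Let $\omega$ and $\omega'$ be regular paths of the same duration $\tau\le\theta$, whose signatures on $[0,\tau]$ agree for $|w|\le m$. Then $\|\Phi_\omega-\Phi_{\omega'}\|_\infty\le2^{-4L}$.
\end{Lemma}

\begin{proof}
Let $\Theta=\exp(L^{2/3})$ and $U=\Pi_\Theta V$. Fix $x\in\R^D$. For complex $\zeta$ with $|\zeta|\le\theta^{-1/4}$, solve the equation with vector fields $\zeta\widetilde V^\Theta$ along $\omega$, starting from $x$. By Lemmas~\ref{Davie}$(a)$ and~\ref{Good}$(b)$, the solution moves by at most
\[
C\sqrt L\,\theta^{1/4}\le C\sqrt L\,2^{-5L/m}<1/\Theta .
\]
It therefore stays in the interior of $\Sigma_\Theta$, where it solves the holomorphic equation with fields $\zeta U$. Its terminal value is holomorphic in $\zeta$, with $j$-th Taylor coefficient $\sum_{|w|=j}S^w_{[0,\tau]}\,U_w\id(x)$.

The same holds for $\omega'$. The difference of the two terminal values is bounded by $1$ on the disc and is $O(\zeta^{m+1})$ at $0$. By Schwarz's lemma its value at $\zeta=1$ is at most $\theta^{(m+1)/4}\le2^{-5L}$ in modulus. Finally, by~(\ref{pert}) and Lemmas~\ref{Davie}$(b)$ and~\ref{Trunc}, replacing $U$ by $V$ changes each flow by at most $C2^L\exp(-cL^{4/3})\le2^{-5L}$.
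\end{proof}

Let $1\le n\le\theta/\delta$. The {\em label} of a lattice path with $n$ steps is its signature truncated at level $m$ if the path is regular, and the symbol $\bot$ otherwise. After rescaling the steps to $(1,\varepsilon)$, each number $|w|!\,S^w$ is an integer of modulus at most $n^{|w|}\le4^{Lm}$. Since $(d+1)^m=k^{o(1)}$, the number of labels is at most
\[
1+2^{(2Lm+2)(d+1)^{m+1}}\le2^{L^{5/4}} .
\]

We compute, by induction on $n$, the number of paths carrying each label and one {\em representative} path for each label other than $\bot$ that occurs. For $n\ge2$ write $n=n_1+n_2$, where $n_1$ is the largest power of $2$ less than $n$. A path is regular if and only if its two pieces are regular and, when $n_1=n_2$, (\ref{R1}) holds on the whole interval. So its label is determined by the labels of the two pieces, and it suffices to run through all pairs of labels. The total time is $2^{O(L^{5/4})}$.

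Let $b=\lceil L^{3/2}\rceil$. Rounding the cumulative probabilities to multiples of $2^{-b}$ gives, for each $n$, a {\em decoding map} from $\F_2^b$ to the labels that occur. The decoding of a uniform letter is within $2^{L^{5/4}-b}\le2^{-5L}$, in total variation, of the label of $Z$.

\subsection{The equal-weight formula}

Let $\Gamma$ be the generator of Lemma~\ref{INWlem} producing $1/\theta$ letters in $\F_2^b$, with $\lambda=2^{-3sL}$. It has error at most $2^{-2L}$ on programs of width $2^{sL}$. Each of its $\lceil20L/m\rceil$ levels adds at most $7sL$ bits, so it uses
\begin{equation}\label{seed}
r\le150\,L^2/s^9
\end{equation}
bits in all.

Let $0\le n\le1/h$ and $y\in\F_2^r$. Cut $[0,nh]$ at the multiples of $\theta$ into {\em blocks}; the last one may be shorter. Decode the $i$-th letter of $\Gamma(y)$ with the map corresponding to the length of the $i$-th block. If no $\bot$ occurs and the concatenation of the representatives is good, let $\gamma_n(y)$ be this concatenation. Otherwise let $\gamma_n(y)$ be the straight path $t\mapsto(t,0,\dots,0)$ of duration $nh$. Set
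\[
G_n(y)=[\gamma_n(y)],\qquad\bar G_n=2^{-r}\sum_{y\in\F_2^r}G_n(y).
\]
In particular $G_0(y)=1$.

\begin{Proposition}\label{Base}
For $0\le n\le1/h$ and every periodic $g\in C^4$,
\[
\|\bar G_ng-P_{nh}g\|_\infty\le C\,2^{-L}\|g\|_{C^4}.
\]
\end{Proposition}

\begin{proof}
Let $Z$ have duration $nh$. Its blocks are independent. So independent uniform letters can be coupled with $Z$ in such a way that they decode to the labels of its blocks, except with probability $2^{-5L}/\theta\le2^{-3L}$.

\smallskip
\noindent$\rhd$ {\em Most generated paths are good.} A sequence of letters fails to give a good path in one of three ways: a $\bot$ occurs, or (\ref{R1}) fails on some dyadic interval longer than $\theta$, or (\ref{R2}) fails. These events, at most $2/\theta+2$ in number, depend only on the labels. By Lemma~\ref{Good}$(a)$ and the coupling, each has probability at most $C2^{-3L}$ under independent letters.

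Each is also detected by a program which stores the first two levels of the signature over the current interval, and a running sum. These numbers lie in $\frac12\delta^2\Z$ and are bounded by $C/\delta$, so the width is at most $2^{CL}\le2^{sL}$. By Lemma~\ref{INWlem} and a union bound, $\Gamma(y)$ fails to give a good path with probability at most $C2^{-2L}/\theta\le2^{-L}$.

\smallskip
\noindent$\rhd$ {\em A program for the equation.} Fix $x$, and a $2^{-4L}$-net of the torus which contains $x$ and has at most $2^{sL}$ points. Consider the program which starts at $x$ and, for each letter, applies the flow along the corresponding representative and moves to a nearest point of the net. On $\bot$ it does not move. Denote its final state by $Y$.

Suppose that the letters decode to the labels of the blocks of some good path $\omega$. By Lemma~\ref{Block}, each step of the program differs from the flow along the corresponding block of $\omega$ by at most $2\cdot2^{-4L}$. By Lemma~\ref{Good}$(c)$, the flow along the rest of $\omega$ multiplies this error by at most $e^{CR}\le2^L$. Hence $Y$ is within $2^{1-3L}/\theta\le2^{-L}$ of $\Phi_\omega(x)$.

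Apply this with the letters $\Gamma(y)$ and $\omega=\gamma_n(y)$, and then with independent letters and $\omega=Z$. The two corresponding means of $g(Y)$ differ by at most $2^{-2L}\|g\|_\infty$, by Lemma~\ref{INWlem}. With the first step, we obtain
\[
\big|\bar G_ng(x)-\E\,g(\Phi_Z(x))\big|\le C\,2^{-L}\|g\|_{C^1}.
\]

\noindent$\rhd$ {\em The random walk.} We have $\E\,g\circ\Phi_Z=Q_\delta^{nh/\delta}g$. Taylor's formula gives $\|(Q_\delta-P_\delta)\varphi\|_\infty\le C\delta^2\|\varphi\|_{C^4}$, and classically $\|P_tg\|_{C^4}\le C\|g\|_{C^4}$ for $t\le1$. A telescoping sum yields $\|Q_\delta^{nh/\delta}g-P_{nh}g\|_\infty\le C\delta\|g\|_{C^4}$.
\end{proof}

\section{Reduction of the error to the Monte Carlo rate}

\subsection{An accurate formula for one short step}

We use the multi-step Richardson--Romberg weights of~\cite{PAG}:
\[
A=\sum_{\ell=1}^Ra_\ell\,(Q_{h/\ell})^\ell,\qquad a_\ell=\frac{(-1)^{R-\ell}\,\ell^R}{\ell!\,(R-\ell)!}.
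\]
By Lagrange interpolation, $\sum_\ell a_\ell\,p(1/\ell)=p(0)$ for every polynomial $p$ of degree less than $R$. In particular the weights of $A$ add up to $1$. Moreover $\|A\|\le(2e)^R\le\Lambda$, and the size of $A$ is at most $2^{dR+1}\le\Lambda$.

\begin{Lemma}\label{Local}
For every $g\in E_3$, $\|Ag-P_hg\|_\infty\le\eta\,\|g\|_\infty$.
\end{Lemma}

\begin{proof}
Let $\|g\|_\infty=1$. For $|\alpha|\le2R+2$ we have $\|\partial^\alpha V\|_\infty\le e^B\Lambda^{|\alpha|}$. For $|w|=j\le2R+2$, Leibniz's rule writes $V_wg$ as a sum of at most $D^jj!$ products of $j+1$ factors, with $j$ derivatives in all. By~(\ref{Bern}),
\[
\|V_wg\|_\infty\le j!\,(C\Lambda^3)^j .
\]
Let $\|w\|$ be $|w|$ plus the number of zeros in $w$. On a path $\omega$ of $A$ each coordinate has constant speed, so $|S^w|\le h^{\|w\|/2}R^{|w|/2}/|w|!$. The same bound holds if $d\omega^i$ is replaced by $|d\omega^i|$. Taylor's formula up to words of length $2R$ then gives
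\[
\Big\|g\circ\Phi_\omega-\sum_{\|w\|\le2R}S^w\,V_wg\Big\|_\infty\le(CRh\Lambda^6)^{R+1/2}.
\]
Similarly $\|P_hg-\sum_{j\le R}h^j\L^jg/j!\|_\infty\le(CRh\Lambda^6)^{R+1}$.

As a formal series, $Q_t=1+t\L+t^2\L_2+\cdots$, because odd powers of $\sqrt t$ cancel. The coefficient of $h^j$ in $(Q_{h/\ell})^\ell$, for $j\ge1$, is therefore a combination of the numbers $\ell^{-j}\binom\ell i$ with $1\le i\le j$. It is a polynomial in $1/\ell$ of degree less than $j$, with constant term $\L^j/j!$. Hence the terms with $\|w\|\le2R$ in $Ag$ add up to $\sum_{j\le R}h^j\L^jg/j!$. Since $\|A\|\le(2e)^R$ and $h\Lambda^6=\Lambda^{-2}$, the total error is at most $(CR\Lambda^{-2})^R\le\Lambda^{-R}$.
\end{proof}

\subsection{Frequencies created by the flows}

A {\em composite path} is a concatenation, of total duration at most $1$, of at most $2k$ paths, each of which is some $\gamma_n(y)$ or a path of $A$. Its length is at most $C2^L$.

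The paths of $A$ and the straight paths $\gamma_n(y)$ have length at most $1$, so Gronwall's lemma controls their flows. For the other pieces, of durations $\tau_i$, we use Lemma~\ref{Good}$(c)$ and the bound $\sum_i\sqrt{L\tau_i}\le\sqrt{2kL}=\sqrt2R$. Thus, for a composite path $\omega$, any interval $I$, and $U$ as in that lemma,
\begin{equation}\label{comp}
\|\Phi^U_{\omega,I}-\id\|_\infty\le CR,\qquad\Lip(\Phi^U_{\omega,I})\le e^{CR}.
\end{equation}

\begin{Lemma}\label{Freq}
Let $\omega$ be a composite path.

\noindent$(a)$ If $q\in\{1,2\}$ and $g\in E_q$, then $\dist(g\circ\Phi_\omega,E_{q+1})\le\eta\,\|g\|_\infty$.

\noindent$(b)$ If $f\in\G_B$, then $\dist(f\circ\Phi_\omega,E_2)\le C\eta$.
\end{Lemma}

\begin{proof}
$(a)$ Let $\|g\|_\infty=1$ and $U=\Pi_\Lambda V$. By Lemma~\ref{Trunc} and by (\ref{pert}), (\ref{Bern}), (\ref{comp}),
\[
\|g\circ\Phi_\omega-g\circ\Phi^U_\omega\|_\infty\le C\Lambda^2e^{CR}\,2^L\exp(-cs^2R^2)\le\eta/2 .
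\]
Let $a=\Lambda^{-q-1/2}$ and $|\mathrm{Im}\,z|_\infty<a$. Apply~(\ref{comp}) to $\widetilde V^\Lambda$. The solution starting from $z$ stays within $Ce^{CR}a<\Lambda^{-q}$ of the solution starting from $\mathrm{Re}\,z$, which is real. So it stays in the interior of $\Sigma_{\Lambda^q}\subset\Sigma_\Lambda$, where it solves the holomorphic equation with fields $U$.

It follows from~(\ref{Bern}) that $g\circ\Phi^U_\omega$ extends to a periodic holomorphic function, bounded by $e^D$, on $\{|\mathrm{Im}\,z|_\infty<a\}$. Its Fourier coefficients are at most $e^De^{-a|\xi|_\infty}$ in modulus. Their sum over $|\xi|_\infty>\Lambda^{q+1}$ is at most $\Lambda^C\exp(-\frac12\Lambda^{1/2})\le\eta/2$.

$(b)$ By Lemma~\ref{Trunc}, $\|f-\Pi_\Lambda f\|_\infty\le\eta$. Apply $(a)$ to $\Pi_\Lambda f$.
\end{proof}

\subsection{The corrected formula}

For $1\le n\le1/h$, define the {\em defect}
\[
\Delta_n(y)=A\,G_{n-1}(y)-G_n(y),
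\]
and let $\bar\Delta_n$ be its mean over $y\in\F_2^r$. The size and the norm of $\Delta_n(y)$ are at most $\Lambda+1$, and its weights add up to $0$. We work with power series in a commuting variable $z$, modulo $z^{1+1/h}$:
\[
G(y)=\sum_{n\ge0}G_n(y)z^n,\qquad\Delta(y)=\sum_{n\ge1}\Delta_n(y)z^n,\qquad(1-zA)\,G(y)=1-\Delta(y).
\]
Let $(y_1,\dots,y_k)$ be the $(r,s,2^{-L})$-walk. Define formulas $\mu_n$, of duration $nh$, by
\begin{equation}\label{Formula}
\sum_{n\ge0}\mu_nz^n=\E\sum_{j=1}^kG(y_j)\,\Delta(y_{j-1})\cdots\Delta(y_1).
\end{equation}
The formula of Theorem~\ref{Main} is $\mu_{1/h}$. Each $\mu_n$ consists of composite paths, and its weights add up to $1$.

For each realization of the walk, the coefficient of $z^n$ on the right-hand side has size and norm at most $k(h^{-1}(\Lambda+1))^{k-1}\le\Lambda^{10k}$. The walk has at most $2^{rs}(2rs\,2^L)^{2k}$ equally likely realizations, and $rs\le150\,kL/s^2$ by~(\ref{seed}). Therefore
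\begin{equation}\label{Size}
\|\mu_n\|\le\Lambda^{10k},\qquad\mathrm{size}(\mu_n)\le2^{2kL(1+1/s)}.
\end{equation}

When~(\ref{Formula}) is multiplied on the left by $1-zA$, the sum over $j$ telescopes to $1-\Delta(y_k)\cdots\Delta(y_1)$. This holds for every realization, so no independence of the $y_j$ is needed. We get $\mu_0=1$ and
\begin{equation}\label{Resid}
\mu_n=A\mu_{n-1}-e_n,\qquad e_n=\sum_{n_1+\dots+n_k=n}\E\,\Delta_{n_k}(y_k)\cdots\Delta_{n_1}(y_1).
\end{equation}

\begin{Proposition}\label{Periodic}
For every periodic $f\in\G_B$, $\ \|\mu_{1/h}f-P_1f\|_\infty\le\Lambda^{Ck}\,2^{-kL(1-1/s)}$.
\end{Proposition}

\begin{proof}
\noindent$\rhd$ {\em The mean defect.} Let $g\in E_2$ with $\|g\|_\infty=1$. We have
\[
\bar\Delta_ng=(A-P_h)\bar G_{n-1}g+P_h(\bar G_{n-1}-P_{(n-1)h})g+(P_{nh}-\bar G_n)g .
\]
By Lemma~\ref{Freq}$(a)$, $\bar G_{n-1}g$ is within $\eta$ of $E_3$. So Lemma~\ref{Local} bounds the first term by $C\Lambda\eta$. Proposition~\ref{Base} and~(\ref{Bern}) bound the other two. Hence
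\begin{equation}\label{Mean}
\|\bar\Delta_ng\|_\infty\le C\Lambda^8\,2^{-L}.
\end{equation}

\noindent$\rhd$ {\em The residual.} Give $E_2$ the $L^2$-norm of the uniform probability on the torus. Let $\Pi=\Pi_{\Lambda^2}$ and $\nu=\dim E_2\le\Lambda^{3D}$. For every continuous periodic $g$,
\begin{equation}\label{Norms}
\|\Pi g\|_2\le\|g\|_\infty,\qquad\|\Pi g\|_\infty\le\sqrt\nu\,\|\Pi g\|_2 .
\end{equation}
Fix $n_1,\dots,n_k\ge1$ with sum $n\le1/h$, and let $F_i(y)$ be the operator $\Pi\Delta_{n_i}(y)$ on $E_2$. By~(\ref{Mean}) and~(\ref{Norms}), the hypotheses of Lemma~\ref{Walk} hold with $M=\Lambda^C$ and $\lambda=2^{-L}$. Set
\[
g_j=\Delta_{n_j}(y_j)\cdots\Delta_{n_1}(y_1)f,\qquad\hat g_j=F_j(y_j)\cdots F_1(y_1)\,\Pi f .
\]
Lemma~\ref{Walk} and~(\ref{Norms}) give $\|\E\,\hat g_k\|_\infty\le\Lambda^{Ck}2^{-kL(1-1/s)}$.

It remains to remove the projections. We have $\hat g_0-g_0=\Pi f-f$ and
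\[
\hat g_j-g_j=\Pi\Delta_{n_j}(y_j)(\hat g_{j-1}-g_{j-1})+(\Pi g_j-g_j).
\]
The function $g_j$ is obtained from $f$ by a formula made of composite paths, of norm at most $(\Lambda+1)^j$. By Lemma~\ref{Freq}$(b)$ and~(\ref{Norms}), $\|\Pi g_j-g_j\|_\infty\le C(1+\sqrt\nu)(\Lambda+1)^j\eta$. By induction, $\|\hat g_k-g_k\|_\infty\le\Lambda^{Ck}\eta$. There are at most $h^{-k}=\Lambda^{8k}$ choices of $n_1,\dots,n_k$, so
\[
\|e_nf\|_\infty\le\Lambda^{Ck}\,2^{-kL(1-1/s)} .
\]

\noindent$\rhd$ {\em Conclusion.} By~(\ref{Size}) and Lemma~\ref{Freq}$(b)$, $\mu_{n-1}f$ is within $C\Lambda^{10k}\eta$ of $E_2\subset E_3$. Lemma~\ref{Local} gives $\|(A-P_h)\mu_{n-1}f\|_\infty\le\Lambda^{Ck}\eta$. By~(\ref{Resid}),
\[
\mu_{1/h}f-P_1f=\sum_{n=1}^{1/h}P_{1-nh}\big((A-P_h)\mu_{n-1}f-e_nf\big).
\]
Each $P_t$ is a contraction for the uniform norm and there are $\Lambda^8$ terms, which proves the claim.
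\end{proof}

\subsection{Proofs of the theorems}\label{Proofs}

We now drop the periodicity assumption. Fix a Gevrey function $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]^D$ and supported in $[-2,2]^D$. For a function $g$, let $g^\sharp$ be the $2\pi\rho$-periodization of $\chi((x-x_0)/\rho)\,g(x)$. By Leibniz's rule, $V_i^\sharp\in\G_{B'}$ for some $B'=B'(B,D)$.

By~(\ref{comp}), the solutions starting from $x_0$ along composite paths move by at most $CR<\rho$. They are therefore the same for $V$ and for $V^\sharp$. Since the coefficients and their first derivatives are bounded, $\sup_t|X_t-x_0|$ has a Gaussian tail for both $SDE$'s. In particular their solutions agree, and remain in $x_0+[-\rho,\rho]^D$, except with probability $Ce^{-c\rho^2}=Ce^{-cs^2kL}$.

\begin{proof}[Proof of Theorem~\ref{Main}]
Given $N$, let $k$ be the largest integer with $2^{2kL(1+1/s)}\le N$. Output $\mu_{1/h}$, completed by terms of weight zero; this is possible by~(\ref{Size}). (If $k$ is below a threshold depending on $d$, output one straight path.) When $k$ increases by $1$, $s$ increases by at most $1$. Hence, with absolute constants,
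\[
2kL=(1+O(1/s))\log_2N,\qquad s\asymp(\log\log N)^{1/11}.
\]

$(a)$ The growth condition on $f$ gives $\Lambda^{-C}f^\sharp\in\G_{B'}$, because $e^{\rho}\le\Lambda^2$. Replacing $(V,f)$ by $(V^\sharp,f^\sharp)$ leaves the cubature sum unchanged. By the Cauchy--Schwarz inequality it changes $\E f(X_1)$ by at most $\Lambda^Ce^{-cs^2kL}$. By Proposition~\ref{Periodic}, the error is at most
\[
\Lambda^{Ck}\,2^{-kL(1-1/s)}=2^{-kL(1-1/s-C/s^2)}\le2^{-kL(1-2/s)}=N^{-\frac12+O(1/s)} .
\]

$(b)$ By~(\ref{Size}), $\sum_i|p_i|\le\Lambda^{10k}=N^{O(1/s^2)}$. A term of $\mu_{1/h}$ is indexed by a realization of the walk, an integer $j\le k$, integers $n_1,\dots,n_{j-1}\in[1,1/h]$, and a term of each $\Delta_{n_i}$. It receives weight zero if $n_1+\dots+n_{j-1}>1/h$. The count~(\ref{Size}) includes all these indices.

The tables of labels and representatives take time $2^{O(L^{5/4})}$. The finite fields involved have degree $O(sL)$ and can be found by exhaustive search. Building a composite path, which has at most $4^L+kR$ linear pieces, and testing~(\ref{R1}) and~(\ref{R2}) then take time $2^{O(L^{5/4})}$ as well. Finally $L^{5/4}=O((s^6\log N)^{5/8})=O((\log N)^{2/3})$.
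\end{proof}

\begin{proof}[Proof of Theorem~\ref{Equal}]
Let $k$ be the largest integer with $150L^2/s^9\le\log_2N$, so that $L\ge c\,s^4\sqrt{\log N}$. Output the $2^r\le N$ paths $\gamma_{1/h}(y)$. The time bound is obtained as above.

Let $g$ be $1$-Lipschitz with $g(x_0)=0$. Then $g^\sharp$ is $C$-Lipschitz and bounded by $C\rho$. Mollifying at scale $2^{-L/4}$ gives a periodic function within $C2^{-L/4}$ of $g^\sharp$, whose $C^4$-norm is at most $C2^{3L/4}$. The weights of $\bar G_{1/h}$ are positive, so Proposition~\ref{Base} and the localization above give
\[
|\bar G_{1/h}\,g(x_0)-\E\,g(X_1)|\le C\,2^{-L/4}\le\exp(-\sqrt{\log N}).
\]
Kantorovich duality completes the proof.
\end{proof}

\section*{Appendix: The lower bound}

We prove Proposition~\ref{Lower} by the rank argument which is standard for small-bias sets (see~\cite{ALO}). Let $n=\lceil\log_2(4N)\rceil$ and $M=2^n$, so that $4N\le M<8N$. For $t\ge1$ set $a(t)=\exp(-\frac14\log^2t)$. Then $a(t)\,t^j\le e^{j^2}$ for all $j$. Define
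\[
v_\sigma(t)=\frac{a(\pi n)}n\sum_{j=1}^n\sigma_j\cos(\pi jt)\quad\mbox{for }\sigma\in\{0,1\}^n,\qquad\lambda=\frac{2n^{3/2}}{a(\pi n)} .
\]
For each pair $(\sigma,\sigma')$ consider the equation and the test function
\[
dX^1_t=dt,\qquad dX^2_t=(v_\sigma-v_{\sigma'})(X^1_t)\circ dW^1_t,\qquad f(x)=a(\lambda)\cos(\lambda x^2),
\]
where $x^2$ is the second coordinate and the other coordinates of $X$ are constant. All these data lie in $\G_1$.

The variable $X^2_1$ is Gaussian, and $\E\cos(\lambda X^2_1)=\exp(-n|\sigma-\sigma'|^2)$. As an $M\times M$ matrix indexed by $(\sigma,\sigma')$, this is the $n$-th tensor power of a symmetric $2\times2$ matrix with eigenvalues $1\pm e^{-n}$. Its eigenvalues are thus at least $(1-e^{-n})^n\ge\frac12$.

The cubature formula replaces this matrix by
\[
\sum_{i=1}^Np_i\cos\Big(\lambda\int_0^1v_\sigma\,d\omega^1_i-\lambda\int_0^1v_{\sigma'}\,d\omega^1_i\Big),
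\]
which has rank at most $2N\le M/2$. The difference of the two matrices therefore has Hilbert--Schmidt norm at least $\frac12\sqrt{M/2}$. One of its entries is at least $1/(2\sqrt{2M})\ge1/(8\sqrt N)$ in modulus. For the corresponding equation the error is at least $a(\lambda)/(8\sqrt N)$. Since $\log\lambda=O(\log^2n)$, the proposition follows. \qed

\small
\begin{thebibliography}{99}
\bibitem{AKM} {\sc Ahmadinejad A., Kelner J., Murtagh J., Peebles J., Sidford A., Vadhan S.} (2020). High-precision estimation of random walks in small space, {\em Proc. FOCS 2020}.
\bibitem{AB} {\sc Alfonsi A., Bally V.} (2021). A generic construction for high order approximation schemes of semigroups using random grids, {\em Numer. Math.}, {\bf 148}; arXiv:1905.08548.
\bibitem{ALO} {\sc Alon N.} (2009). Perturbed identity matrices have high rank: proof and applications, {\em Combin. Probab. Comput.}, {\bf 18}:3--15.
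\bibitem{AGHP} {\sc Alon N., Goldreich O., H{\aa}stad J., Peralta R.} (1992). Simple constructions of almost $k$-wise independent random variables, {\em Random Structures Algorithms}, {\bf 3}:289--304.
\bibitem{BCG} {\sc Braverman M., Cohen G., Garg S.} (2018). Hitting sets with near-optimal error for read-once branching programs, {\em Proc. STOC 2018}, 353--362.
\bibitem{CLL} {\sc Cass T., Litterer C., Lyons T.} (2013). Integrability and tail estimates for Gaussian rough differential equations, {\em Ann. Probab.}, {\bf 41}:3026--3050.
\bibitem{DEW} {\sc Chen B., Cohen G., Doron D., Khaskelberg Y., Ta-Shma A.} (2026). Toward improving Nisan's PRG via deweightization, ECCC Report TR26-064.
\bibitem{CDRST} {\sc Cohen G., Doron D., Renard O., Sberlo O., Ta-Shma A.} (2021). Error reduction for weighted PRGs against read once branching programs, {\em Proc. CCC 2021}.
\bibitem{CDMR} {\sc Creutzig J., Dereich S., M\"uller-Gronbach T., Ritter K.} (2009). Infinite-dimensional quadrature and approximation of distributions, {\em Found. Comput. Math.}, {\bf 9}:391--429.
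\bibitem{DAV} {\sc Davie A.M.} (2008). Differential equations driven by rough paths: an approach via discrete approximation, {\em Appl. Math. Res. Express}, abm009.
\bibitem{FV} {\sc Friz P., Victoir N.} (2010). {\em Multidimensional Stochastic Processes as Rough Paths}, Cambridge University Press.
\bibitem{HOZ} {\sc Hoza W.M.} (2021). Better pseudodistributions and derandomization for space-bounded computation, {\em Proc. RANDOM 2021}.
\bibitem{INW} {\sc Impagliazzo R., Nisan N., Wigderson A.} (1994). Pseudorandomness for network algorithms, {\em Proc. STOC 1994}, 356--364.
\bibitem{JMRW} {\sc Jeronimo F.G., Mittal T., Roy S., Wigderson A.} (2022). Almost Ramanujan expanders from arbitrary expanders via operator amplification, {\em Proc. FOCS 2022}; arXiv:2209.07024.
\bibitem{KCF} {\sc Koepernik P., Coxon T., Foster J.} (2026). ARCANE: Scalable high-degree cubature formulae for simulating SDEs without Monte Carlo error, arXiv:2602.17151.
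\bibitem{KUS} {\sc Kusuoka S.} (2001). Approximation of expectation of diffusion process and mathematical finance, {\em Adv. Stud. Pure Math.}, {\bf 31}:147--165.
\bibitem{LL} {\sc Litterer C., Lyons T.} (2012). High order recombination and an application to cubature on Wiener space, {\em Ann. Appl. Probab.}, {\bf 22}:1301--1327.
\bibitem{LP} {\sc Luschgy H., Pag\`es G.} (2006). Functional quantization of a class of Brownian diffusions: a constructive approach, {\em Stochastic Process. Appl.}, {\bf 116}:310--336.
\bibitem{LV} {\sc Lyons T., Victoir N.} (2004). Cubature on Wiener space, {\em Proc. R. Soc. Lond. A}, {\bf 460}:169--198.
\bibitem{MRY} {\sc M\"uller-Gronbach T., Ritter K., Yaroslavtseva L.} (2015). On the complexity of computing quadrature formulas for marginal distributions of SDEs, {\em J. Complexity}, {\bf 31}:110--145.
\bibitem{NIS} {\sc Nisan N.} (1992). Pseudorandom generators for space-bounded computation, {\em Combinatorica}, {\bf 12}:449--461.
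\bibitem{ODY} {\sc Ouyang D., Dick J., Ye Z.} (2026). Randomly shifted lattice rules for SDEs with constant diffusion: error bounds uniform in time discretization and dimension, arXiv:2611.07424.
\bibitem{OPH} {\sc Ouyang D., Pan Z., He Z.} (2026). Quasi-Monte Carlo for SDE simulation: error analysis and dimensionality reduction, arXiv:2606.24207.
\bibitem{PAG} {\sc Pag\`es G.} (2007). Multi-step Richardson--Romberg extrapolation: remarks on variance control and complexity, {\em Monte Carlo Methods Appl.}, {\bf 13}:37--70.
\bibitem{PP} {\sc Pag\`es G., Printems J.} (2005). Functional quantization for numerics with an application to option pricing, {\em Monte Carlo Methods Appl.}, {\bf 11}:407--446.
\bibitem{PS} {\sc Pag\`es G., Sellami A.} (2011). Convergence of multi-dimensional quantized SDE's, {\em S\'eminaire de Probabilit\'es XLIII}, Lecture Notes in Math. 2006, 269--307.
\bibitem{PV} {\sc Pyne E., Vadhan S.} (2021). Pseudodistributions that beat all pseudorandom generators, {\em Proc. CCC 2021}.
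\bibitem{SK} {\sc Snow L., Krishnamurthy V.} (2025). Efficient neural SDE training using Wiener-space cubature, arXiv:2502.12395.
\bibitem{STE} {\sc Stein E.M.} (1970). {\em Singular Integrals and Differentiability Properties of Functions}, Princeton University Press.
\bibitem{TS} {\sc Ta-Shma A.} (2017). Explicit, almost optimal, epsilon-balanced codes, {\em Proc. STOC 2017}, 238--251.
\end{thebibliography}

\end{document}
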